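# Hydraulic jumps for the free boundary Euler equations up to the Onsager exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a classical argument of Rayleigh, a smooth flow of an ideal fluid cannot join two uniform streams of different depths. We show that such a transition exists as a weak solution, and we find the sharp Hölder threshold. For every pair of conjugate depths and every $\alpha<1/3$, we construct a steady $C^\alpha$ solution of the three-dimensional free boundary Euler equations which has a smooth monotone surface and equals the two streams outside a bounded region. It loses exactly the energy predicted by Rayleigh, with no viscosity, bed friction or forcing other than gravity. For $\alpha>1/3$ there is no such solution. The existence part follows from an $h$-principle for slowly varying open channel flows, proved by a Newton–Nash iteration in which the streamwise coordinate acts as time.

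## 1. Introduction

We consider a layer of ideal fluid of unit density over a flat bed, under gravity $g>0$. The streamwise coordinate is $x_1\in\mathbb R$, the spanwise one is $x_2\in\mathbb T=\mathbb R/2\pi\mathbb Z$, and the fluid occupies $\Omega=\{0<x_3<h(x_1,x_2)\}$. The steady equations are

$$
\begin{cases}
\operatorname{div}(u\otimes u)+\nabla p+ge_3=0,\quad \operatorname{div}u=0&\text{in }\Omega,\\
u\cdot n=0&\text{on }\partial\Omega,\\
p=0&\text{on }\{x_3=h\}.
\end{cases}\tag{E}
$$

A uniform stream of depth $h$ and discharge $Q$ is the solution $u=(Q/h)e_1$, $p=g(h-x_3)$. In a hydraulic jump, a fast shallow stream turns into a slow deep one across a turbulent zone. Our aim is to decide whether (E) can describe this phenomenon.

**Definition 1.1** (Steady flows and jumps). A *steady flow* is a triple $(h,u,p)$, with $h\in C^1(\mathbb R\times\mathbb T)$ positive and $u,p$ continuous on $\overline\Omega$, which satisfies the equations in (E) in the sense of distributions and the boundary conditions pointwise. It is a *jump* from depth $h_->0$ to depth $h_+>0$, with discharge $Q>0$, if
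$$h\to h_\pm,\qquad u\to (Q/h_\pm)e_1,\qquad p-g(h_\pm-x_3)\to0$$
uniformly as $x_1\to\pm\infty$.

The flow force and the energy flux of a steady flow are

$$
\mathcal S(x_1)=\frac1{2\pi}\int_{\mathbb T}\int_0^h(u_1^2+p)\,dx_3dx_2,\qquad
\mathcal E(x_1)=\frac1{2\pi}\int_{\mathbb T}\int_0^h\Big(\frac{|u|^2}2+p+gx_3\Big)u_1\,dx_3dx_2 .
$$

The flow force is always constant (Lemma 6.2), and it equals $Q^2/h+gh^2/2$ on a uniform stream. A jump with $h_-\ne h_+$ must therefore obey Bélanger's relation

$$Q^2=\tfrac12\, g\,h_-h_+(h_-+h_+).\tag{1.1}$$

On a uniform stream $\mathcal E=Q^3/(2h^2)+gQh$, so (1.1) gives Rayleigh's formula [Ray14]

$$\mathcal E(-\infty)-\mathcal E(+\infty)=\frac{gQ\,(h_+-h_-)^3}{4h_-h_+}.\tag{1.2}$$

Since $\mathcal E$ is constant for classical solutions, there are no classical jumps with $h_-\neq h_+$. We refer to [BL54], [H+21, Section 5.4] and [CWW18, Theorem 4.8] for this obstruction and its extensions. The existence results known to us avoid it by changing the model. There are internal fronts between two fluids [AT89], and Stevenson and Tice [ST25] recently constructed bores for the Navier–Stokes equations in a shallow layer on an incline.

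In hydraulics the loss (1.2) is attributed to turbulence. Its value does not involve the viscosity, so it is natural to look for it in the anomalous dissipation of rough Euler flows predicted by Onsager [Ons49]. For time-dependent flows the threshold is the Hölder exponent $1/3$: see [CET94] for conservation above it, and [Ise18, BDSV19, GR24] for its failure below. Steady weak solutions were built by convex integration in $L^\infty$ by Choffrut and Székelyhidi [CS14], and in $C^\alpha$ for a small $\alpha>0$ by Enciso, Peñafiel-Tomás and Peralta-Salas [EPP25]. These two works have no free surface and do not address (1.2). Our main result is the following.

**Theorem A.** *Let $g>0$.*

1. *Let $0<h_-<h_+$ and let $Q>0$ be given by (1.1). For every $\alpha\in(0,1/3)$ and every $\eta>0$ there is a jump from $h_-$ to $h_+$, with discharge $Q$, such that:*
   - *$h$ is smooth, independent of $x_2$ and non-decreasing;*
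   - *$u,p\in C^\alpha(\overline\Omega)$ and $\inf u_1>0$;*
   - *the flow coincides with the two uniform streams for $|x_1|$ large;*
   - *$\mathcal E$ satisfies (1.2) and differs by at most $\eta$ from a non-increasing function of $x_1$.*

2. *If a jump has $u\in C^\alpha_{\rm loc}(\Omega)$ for some $\alpha>1/3$, then $h_-=h_+$.*

**Remark 1.2.** We add some comments on the statement.

- The ratio $h_+/h_-$ is arbitrary, so every upstream Froude number larger than $1$ is covered.
- After a Galilean transformation the jump becomes a bore advancing into water at rest. It travels at the Rankine–Hugoniot speed of the shallow water system.
- Part (2) is Rayleigh's argument combined with [CET94]. The new content is part (1), which shows that this argument is sharp.
- The velocity in the transition zone is three-dimensional.
- The net loss is exactly (1.2), but we do not prove the local energy inequality of [DR00]. We also do not treat $\alpha=1/3$.

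The last point leads to two questions.

**Open Question 1.** Is there a jump of class $C^\alpha$, with $\alpha$ close to $1/3$, such that $\operatorname{div}\big((|u|^2/2+p+gx_3)u\big)\le0$?

**Open Question 2.** Can a jump as in Theorem A be obtained as a vanishing viscosity limit of free boundary Navier–Stokes flows?

Theorem A rests on a general fact. For slowly varying flows of regularity below $1/3$, the balances of mass and momentum are the only constraints.

**Definition 1.3** (Profiles). A *profile* is a pair of smooth positive functions $h(X)$, $X\in\mathbb R$, and $U(X,x_3)$, $0\le x_3\le h(X)$. Both are required to be independent of $X$ on $\{X\le-1\}$ and on $\{X\ge1\}$, and the quantities

$$Q=\int_0^hU\,dx_3,\qquad S=\int_0^hU^2\,dx_3+\frac{gh^2}2\tag{1.3}$$

are required to be constant.

**Theorem B.** *Let $(h,U)$ be a profile and let $\alpha\in(0,1/3)$. There is $c>0$ such that, for every sufficiently small $\varepsilon>0$, there is a steady flow with surface $x_3=h(\varepsilon x_1)$ and*

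$$\|u-U(\varepsilon x_1,x_3)e_1\|_{C^\alpha(\overline\Omega)}+\|p-g(h(\varepsilon x_1)-x_3)\|_{C^\alpha(\overline\Omega)}\le\varepsilon^c.$$

*Both differences vanish for $|x_1|\ge2/\varepsilon$.*

The proof is a convex integration scheme in the line of [DLS13, BDIS15]. Since $u_1>0$, the coordinate $x_1$ can serve as time. This device is familiar from autonomous transport problems, see for instance [Aiz78, JS25]. Waves with different directions are kept apart in $x_1$, and the resulting oscillating stress is absorbed by a linear correction. This is the Newton–Nash mechanism of Giri and Radu [GR24], which is related to the temporal correctors of [CL22].

The linear step needs a different treatment here. The pressure is nonlocal in $x_1$ as well, so we cannot integrate the linearized equation as in [GR24]. Moreover, the correction must not reach the free surface. We solve the linearized equation by an algebraic division of operators, and we show that the solution is negligible away from its source (Lemma 5.2). The commutator identity behind this division is of the type used for the regularity of particle trajectories [Che92]. We propagate many space and material derivatives as in [BMNV23], and we work on growing supports as in [IO16, EPP25].

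**Plan of the paper.** Section 2 fixes the notation. In Section 3 we choose the parameters and turn a profile into an approximate flow. Section 4 contains the technical tools. Theorem B is proved in Section 5 and Theorem A in Section 6.

## 2. Notation

For a matrix field we set $(\operatorname{div}M)_i=\partial_lM_{il}$. The supremum norm is $\|\cdot\|$. We write $a\lesssim b$ if $a\le Cb$, where the constant may depend on the profile, on $g$, on the exponents and integers fixed in Subsection 3.1 and on the number of derivatives involved. It never depends on $\varepsilon$ or on the iteration index $q$. An *absolute* constant depends on none of these quantities.

The iteration takes place on the torus $\mathbb T_\varepsilon=(\mathbb R/2\pi\lceil4/\varepsilon\rceil\mathbb Z)^3$, and all functions are $2\pi$-periodic in $x_2$. On $\mathbb T_\varepsilon$ we use

$$\mathbb E=\nabla\Delta^{-1},\qquad \mathbb Q=\mathbb E\operatorname{div},\qquad\mathbb P=I-\mathbb Q,$$

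where $\Delta^{-1}$ acts on the mean-free part of a function. By scaling, the Calderón–Zygmund bounds for $\mathbb Q$ are uniform in $\varepsilon$, and the norm of $\mathbb E$ on $L^p$ is $\lesssim1/\varepsilon$.

## 3. Construction of the approximate flow

### 3.1. Choice of parameters

Fix $\beta\in(\alpha,1/3)$. We choose $b\in(1,2)$ close to $1$, and an exponent $m<1$, such that

$$4\beta b<1+\beta,\qquad 2\beta b^2<1-\beta,\qquad 1-\beta+2\beta(b-1)^2<m<b+\beta b-2\beta b^2.\tag{3.1}$$

The last interval has length $(b-1)(1+\beta-4\beta b)$, so this is possible because $\beta<1/3$. We set

$$\lambda_q=\varepsilon^{-b^q},\qquad\delta_q=\lambda_q^{-2\beta},\qquad T_q=\lambda_q^{1-\beta},\qquad\rho_q=\delta_{q+1}.$$

The step from $q$ to $q+1$ uses a small exponent $0<\sigma\le(\beta-\alpha)/4$ and the quantities

$$\kappa=\lambda_q^\sigma,\quad\Lambda=\kappa^2\lambda_q,\quad T=\kappa T_q,\quad A=\kappa\delta_{q+1},\quad\mu=\lambda_q^m,\quad\rho=\rho_{q+1},$$

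$$\lambda=\lfloor\lambda_{q+1}/\kappa\rfloor,\qquad\hat T=A^{1/2}\lambda,\qquad\vartheta=\frac{\kappa A\Lambda^2}{\mu T},\qquad Z=\frac{\kappa A\Lambda}\mu=\frac{\vartheta T}\Lambda .$$

If $\sigma$ and then $\varepsilon$ are small enough, for all $q$ we have

$$\rho^{-1}\le T,\qquad\kappa T\le\mu\le\Lambda,\qquad\kappa\Lambda\le\lambda\le\lambda_q^2,\tag{3.2}$$

$$A\vartheta+\frac{A^{1/2}\mu}\lambda+\frac{A\Lambda}\lambda\le\frac{\delta_{q+2}}\kappa .\tag{3.3}$$

Indeed, for $\sigma=0$ each bound compares powers of $\lambda_q$, and the comparison is strict by (3.1). The three terms in (3.3) use respectively the lower bound on $m$, the upper bound on $m$, and $2\beta b<1$. It follows that

$$\vartheta\le\kappa^{-1},\qquad Z^2\le A\vartheta\le A,\qquad\mu\le\hat T\le\lambda.\tag{3.4}$$

Next we fix a large integer $N$. A size of the form $\lambda_q^C\kappa^{-N}$, with $C$ an absolute constant, is called *negligible*. Only finitely many such $C$ occur below, and we take $N$ so large that all these sizes are at most $\delta_{q+2}/\kappa$. Finally we fix integers

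$$K\ge(2N+2)/\sigma,\qquad K'=K+2N+2,\qquad L\ge(2K+2)/\sigma .$$

The parameter $\varepsilon$ is chosen last. Since $\kappa\ge\varepsilon^{-\sigma}$, any fixed positive power of $\kappa$ absorbs the implicit constants.

### 3.2. Construction of the subsolution

Write $X=\varepsilon x_1$ and $\Omega=\{0<x_3<h(X)\}$.

**Lemma 3.1.** *There are $\bar u$, $\bar p$ and a symmetric matrix $\bar R$, smooth on $\overline\Omega$ and independent of $x_2$, such that*

$$\operatorname{div}(\bar u\otimes\bar u)+\nabla\bar p+ge_3=\operatorname{div}\bar R,\qquad\operatorname{div}\bar u=0 .$$

*The pair $(\bar u,\bar p)$ satisfies the boundary conditions in (E), and $\bar R=0$ on $\partial\Omega$. The fields $\bar u-Ue_1$, $\bar p-g(h-x_3)$ and $\bar R$ vanish for $|X|\ge1$ and are $O(\varepsilon)$ in every $C^n$ norm.*

*Proof.* Let $W=-\partial_X\int_0^{x_3}U$ and $\bar u=(U,0,\varepsilon W)$. This field is divergence-free and tangent to the bed. Since $Q$ is constant, $W=Uh'$ on the surface, so it is tangent there too. Define

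$$r=\int_0^{x_3}\big(\partial_X(U^2)+\partial_3(UW)+gh'\big),\qquad s=-\int_{x_3}^h\big(\partial_X(UW)+\partial_3(W^2)-\partial_Xr\big).$$

On the surface $s=0$ and $r=dS/dX=0$. Let $\theta(x_3)$ be smooth, equal to $1$ near $0$ and equal to $0$ for $x_3\ge\frac12\min h$. Put
$$a=\tfrac12s(X,0)\,x_3^2\,\theta,\qquad p_1=-\varepsilon^2s(X,0)\,\theta.$$
We set $\bar p=g(h-x_3)+p_1$ and

$$\bar R_{11}=\varepsilon^2\partial_3^2a+p_1,\qquad\bar R_{13}=\bar R_{31}=\varepsilon r-\varepsilon^3\partial_X\partial_3a,\qquad\bar R_{33}=\varepsilon^2s+\varepsilon^4\partial_X^2a+p_1,$$

with the other entries equal to zero. The terms containing $a$ form a divergence-free matrix, so the equation follows from the definitions of $r$ and $s$. On the bed, $r=\partial_3a=a=0$ and $\varepsilon^2\partial_3^2a=\varepsilon^2s=-p_1$, so $\bar R=0$ there. The remaining assertions are immediate. ∎

### 3.3. Extension to the torus and cutoffs

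For small $s\ge0$ let

$$\omega(s)=\{|\varepsilon x_1|<2-s,\ \ s<x_3/h(\varepsilon x_1)<1-s\},\qquad\omega=\omega(0).$$

We regard these sets as subsets of $\mathbb T_\varepsilon$. The distance from $\omega(s+s')$ to the complement of $\omega(s)$ is $\gtrsim s'$.

For a large $H$, extend $U$ from $\{|X|\le2,\ 0\le x_3\le h\}$ to a smooth positive function on $\mathbb R^2$ which equals $1$ when $|X|\ge3$ or $x_3\notin(-1,H)$. We arrange that its integrals in $x_3$ over $(-1,0)$ and $(0,H)$ equal $1$ and $H$. The formula $\bar u=(U,0,\varepsilon W)$ then extends $\bar u|_\omega$ to a divergence-free field on $\mathbb T_\varepsilon$. Uniformly in $\varepsilon$,

$$\bar u_1\gtrsim1,\qquad|\bar u_2|+|\bar u_3|\lesssim\varepsilon,\qquad\|\nabla^n\bar u\|\lesssim1 .$$

We also fix cutoffs $\chi_q$, supported in $\omega(10\rho_q)$ and equal to $1$ on $\omega(11\rho_q)$, with $\|\nabla^n\chi_q\|\lesssim\rho_q^{-n}$.

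## 4. Preliminaries

In this section $q$ is fixed and $v$ is a smooth divergence-free field on $\mathbb T_\varepsilon$. We write $D=v\cdot\nabla$, and $G$ denotes the matrix such that $Gw=w\cdot\nabla v$. We assume that

$$
\begin{gathered}
|v|\lesssim1,\qquad v_1\gtrsim1,\qquad v=\bar u\ \text{ outside }\omega(10\rho),\\
\|\nabla^nD^jG\|\lesssim T_q\,\Lambda^nT^j\qquad(n\ge0,\ j\le K').
\end{gathered}\tag{4.1}
$$

### 4.1. Classes of functions

Given scales $(\Lambda',T')$, we write $f\in\mathcal C^k(B)$ if

$$\|\nabla^nD^jf\|\lesssim B\,\Lambda'^{\,n}\,T'^{\,j}\qquad\text{for all }n\ge0,\ 0\le j\le k .$$

We use three choices of scales, and denote the corresponding classes by

$$\mathcal C_{\rm s}\ \text{ for }(\Lambda,T),\qquad\mathcal C_{\rm m}\ \text{ for }(\Lambda,\mu),\qquad\mathcal C_{\rm f}\ \text{ for }(\lambda,\hat T).$$

They increase in this order. The same notation applies to functions defined on a subdomain. We call $f$ *regular of size $B$* if $\|\nabla^nf\|\lesssim BT^n$ for all $n$. By (3.2), cutoffs at scale $\rho$ are regular of size $1$.

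**Lemma 4.1.** *Let $k\le K'$ and let $\mathcal C$ be any of the three classes.*

1. *$\mathcal C^k(B)\,\mathcal C^k(B')\subset\mathcal C^k(BB')$. A smooth function of an element of $\mathcal C^k(1)$, whose values lie in a fixed compact subset of the domain, belongs to $\mathcal C^k(1)$.*
2. *$\nabla$ maps $\mathcal C^k(B)$ to $\mathcal C^k(B\Lambda')$, and $D$ maps it to $\mathcal C^{k-1}(BT')$. If $f\in\mathcal C^k(B)$ and $Df\in\mathcal C^k(BT')$, then $f\in\mathcal C^{k+1}(B)$.*
3. *We have $v\in\mathcal C_{\rm s}^{K'}(1)$. Regular functions of size $B$ belong to $\mathcal C^{K'}_{\rm s}(B)$. If $H$ is a fixed smooth periodic function, then $H(\mu x_1)\in\mathcal C_{\rm m}^{K'}(1)$ on $\omega$.*

*Proof.* Part (1) follows from the product and chain rules. For (2), the identity $[D,\partial_i]=-\partial_iv\cdot\nabla$ gives $D^j\nabla f=\sum_{l\le j}c_l\nabla D^lf$. Here $c_l$ is a polynomial in the $D^sG$ with $s<j$, and $\|\nabla^nc_l\|\lesssim T^{j-l}\Lambda^n$. The other claims in (2) follow from the definition.

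For (3), we use $Dv=Gv$ and induction to get $v\in\mathcal C^{K'}_{\rm s}(1)$. By the chain rule, $D^jf$ is a sum of terms $\nabla^if\,(D^{j_1}v,\dots,D^{j_i}v)$ with $i+j_1+\dots+j_i=j$. Since $T\le\mu\le\Lambda$, the last two claims follow. ∎

### 4.2. Commutators with the pressure

A *word* is a composition of copies of $\mathbb Q$ and of multiplications by the matrices $D^jG$ and $D^jG^{\mathsf T}$. We give weight $0$ to $\mathbb Q$ and weight $j+1$ to these matrices. An *operator of weight $s$* is a finite linear combination of words of total weight $s$. The words and the coefficients are independent of $q$ and $\varepsilon$.

**Lemma 4.2.** *Let $\mathcal A$ be an operator of weight $s$.*

1. *$[D,\mathcal A]$ has weight $s+1$.*
2. *If $k+s\le K'$, then $\mathcal A$ maps $\mathcal C^k(B)$ to $\mathcal C^k(\kappa BT^s)$. If $k\le K'$, then $\mathbb E$ maps $\mathcal C^k(B)$ to $\mathcal C^k(\lambda_q^2B)$.*
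3. *Let $s\le K'$ and let $f$ be supported in $\overline{\omega(9\rho)}$. Then $\mathcal Af$ is regular of size $\kappa T^s\|f\|$ outside $\omega(8\rho)$.*

*Proof.* For a scalar $\phi$ and a divergence-free field $w$ we have
$$\mathbb PD\nabla\phi=-\mathbb PG^{\mathsf T}\nabla\phi,\qquad\operatorname{div}Dw=\operatorname{div}Gw.$$
For any field $V$ we have $\operatorname{div}DV=D\operatorname{div}V+\operatorname{div}GV$. Writing $[D,\mathbb Q]=\mathbb PD\mathbb Q-\mathbb QD\mathbb P$ and $D\mathbb E=\mathbb PD\mathbb E+\mathbb QD\mathbb E$, we obtain

$$[D,\mathbb Q]=-\mathbb PG^{\mathsf T}\mathbb Q-\mathbb QG\mathbb P,\qquad[D,\mathbb E]=(\mathbb QG-\mathbb PG^{\mathsf T})\,\mathbb E .\tag{4.2}$$

This proves (1). It also shows that
$$D^j\mathcal A=\sum_{i\le j}\mathcal A_iD^{j-i},\qquad D^j\mathbb E=\sum_{i\le j}\mathcal A_i'\,\mathbb E\,D^{j-i},$$
where $\mathcal A_i$ has weight $s+i$ and $\mathcal A_i'$ has weight $i$.

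Fix $p=\max\{4,9/\sigma\}$. The operator $\mathbb Q$ is bounded on $L^p$ and commutes with $\nabla$. Hence (4.1) gives, for $f\in\mathcal C^k(B)$ and $j\le k$,

$$\|\nabla^nD^j\mathcal Af\|_{L^p}\lesssim|\mathbb T_\varepsilon|^{1/p}\,BT^s\Lambda'^{\,n}T'^{\,j}.$$

We return to the supremum norm by the inequality
$$\|f\|\lesssim\Lambda'^{\,3/p}\big(\|f\|_{L^p}+\Lambda'^{-1}\|\nabla f\|_{L^p}\big).$$
The total loss is $(|\mathbb T_\varepsilon|\Lambda'^3)^{1/p}\lesssim\lambda_q^{9/p}\le\kappa$. For $\mathbb E$ there is a further factor $1/\varepsilon\le\lambda_q$. This proves (2).

For (3), let $d$ be the distance from $\overline{\omega(9\rho)}$. Say that $f$ has property $(B,r)$ if
$$\|f\|_{L^p}\lesssim B\qquad\text{and}\qquad\|\nabla^nf\|_{L^p(d>r)}\lesssim BT^n\quad\text{for all }n.$$
Multiplication by $D^jG$ or its transpose turns $(B,r)$ into $(BT^{j+1},r)$, because $v=\bar u$ where $d>0$.

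If $r'\gtrsim1/T$, the operator $\mathbb Q$ turns $(B,r)$ into $(B,r+r')$. To see this, split $f=\theta f+(1-\theta)f$, where $\theta$ is regular, vanishes for $d\le r$ and equals $1$ for $d\ge r+r'/2$. The first part is handled by the $L^p$ bound for $\mathbb Q$. For the second part we use that, for $n\ge1$, the $n$-th derivatives of the kernel of $\mathbb Q$ have $L^1$ norm $\lesssim r'^{-n}$ on $\{|x|\ge r'/2\}$.

The words have bounded length, so we may take $r'$ to be a small fixed multiple of $\rho$. The local Sobolev inequality then gives (3). ∎

### 4.3. Inverse divergence with compact support

**Lemma 4.3.** *There is an absolute constant $C$ such that the following hold for $k\le K'$ and $3\le j\le10$.*

1. *Let $f\in\mathcal C^k(B)$ be a scalar with zero mean, supported in $\omega(j\rho)$. Then $f=\operatorname{div}V$ for some $V\in\mathcal C^k(\lambda_q^CB)$ supported in $\omega((j-1)\rho)$.*
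2. *Let $f\in\mathcal C^k(B)$ be the divergence of a smooth symmetric matrix $M$ supported in $\omega(j\rho)$. Then $f=\operatorname{div}R$ for some symmetric $R\in\mathcal C^k(\lambda_q^CB)$ supported in $\omega((j-2)\rho)$.*

No bound on $M$ is assumed in (2).

*Proof.* (1) Let $\theta$ be a regular cutoff, equal to $1$ on $\omega((j-\frac12)\rho)$ and supported in $\omega((j-1)\rho)$. Then
$$f=\operatorname{div}(\theta\,\mathbb Ef)+f_1,\qquad f_1=-\nabla\theta\cdot\mathbb Ef.$$
Lemma 4.2 bounds $\theta\,\mathbb Ef$. The field $\mathbb Ef$ is harmonic outside $\omega(j\rho)$, so interior estimates show that $f_1$ is regular of size $\lambda_q^CB$. It also has zero mean.

In the coordinates $(x_1,x_2,x_3/h(\varepsilon x_1))$, the set $\omega((j-1)\rho)$ is the product of two intervals and a circle, of lengths $\lesssim\lambda_q$. There we solve the divergence equation by integrating in one variable at a time, after subtracting a fixed bump function times the marginal. This loses no derivatives and keeps the support in the product set. The Piola transform brings the solution back to the original coordinates. We obtain a regular field $V_1$ of size $\lambda_q^CB$ with $\operatorname{div}V_1=f_1$, and we conclude by Lemma 4.1(3).

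(2) Applying (1) to each component gives a matrix $R^0$ with $\operatorname{div}R^0=f$. The matrix $R^0-M$ is divergence-free, and $x_1,x_3$ are single-valued on $\omega$. Integrating by parts against these two coordinates gives $\int(R^0_{13}-R^0_{31})=0$.

For $i=1,3$ we add to $R^0_{i2}$ a multiple of a fixed bump function of $(x_1,x_3)$, chosen so that $\int(R^0_{i2}-R^0_{2i})=0$. This does not change $\operatorname{div}R^0$. By (1) we can now write
$$\tfrac12(R^0_{il}-R^0_{li})=\partial_nV_{iln},\qquad V_{iln}=-V_{lin}.$$
The tensor $Y_{iln}=V_{iln}-V_{inl}-V_{lni}$ is antisymmetric in $(l,n)$, and $Y_{iln}-Y_{lin}=2V_{iln}$. Therefore $R_{il}=R^0_{il}-\partial_nY_{iln}$ is symmetric and $\operatorname{div}R=f$. ∎

### 4.4. Transport across a slab

**Lemma 4.4.** *Let $v'$ be a field with $|v'|\lesssim1$, $v'_1\gtrsim1$ and $\|\nabla^{n+1}v'\|\lesssim T\Lambda^n$ for all $n$. Suppose that $v'\cdot\nabla f+Yf=d$ on a slab $\{|x_1-s|\le1/T\}$, where*
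$$\|\nabla^nY\|\lesssim T\Lambda^n,\qquad\|\nabla^nd\|\lesssim BT\Lambda^n.$$
*Suppose also that the tangential derivatives of order $n$ of $f$ on $\{x_1=s\}$ are $\lesssim B\Lambda^n$. Then $\|\nabla^nf\|\lesssim B\Lambda^n$ on the slab.*

*Proof.* Divide the equation by $v_1'$ and regard $x_1$ as time. Derivatives in $(x_2,x_3)$ are bounded by induction on their order and Grönwall's inequality, on a time interval of length $1/T$. Derivatives in $x_1$ are then read off from the equation, using $T\le\Lambda$. ∎

### 4.5. A geometric lemma

**Lemma 4.5.** *There are nonzero $k_1,\dots,k_6\in\{0\}\times\mathbb Z^2$, vectors $m_1,\dots,m_6\in\mathbb R^3$ and smooth positive functions $\Gamma_j$ such that*

$$M=\sum_{j=1}^6\Gamma_j(M,\xi_1,\dots,\xi_6)^2\,(\xi_j\times m_j)\otimes(\xi_j\times m_j)$$

*for every symmetric $M$ close to $I$ and all $\xi_j$ close to $k_j$.*

*Proof.* Let $d_j$ be the six vectors $(1,\pm1,0)$, $(1,0,\pm1)$, $(0,1,\pm1)$. The matrices $d_j\otimes d_j$ form a basis of the symmetric matrices, and their sum is $4I$. Choose a nonzero $k_j\in\{0\}\times\mathbb Z^2$ orthogonal to $d_j$, and set $m_j=d_j\times k_j/|k_j|^2$, so that $k_j\times m_j=d_j$. The basis property and the positivity of the coefficients persist under small perturbations. ∎

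## 5. Proof of Theorem B

### 5.1. Plan of the proof

We construct smooth fields on $\mathbb T_\varepsilon$, with $R_q$ symmetric, that solve

$$\operatorname{div}\big(u_q\otimes u_q-\bar u\otimes\bar u+\chi_q\bar R\big)+\nabla\Pi_q=\operatorname{div}R_q,\qquad\operatorname{div}u_q=0 .\tag{5.1}$$

With $D_q=u_q\cdot\nabla$, the inductive assumptions are as follows.

- **(I1)** $u_q-\bar u$ and $R_q$ are supported in $\omega(\rho_q)$.
- **(I2)** $\|\nabla^{n+1}u_q\|\le T_q\lambda_q^n$ and $\|\nabla^nR_q\|\le\delta_{q+1}\lambda_q^n$ for $0\le n\le L$.
- **(I3)** $\|D_q^k\nabla u_q\|\le T_q^{k+1}$ and $\|D_q^kR_q\|\le\delta_{q+1}T_q^k$ for $0\le k\le K$.

**Proposition 5.1.** *Let $\varepsilon$ be sufficiently small, independently of $q$. Assume that (5.1) and (I1)–(I3) hold at level $q$, and that $\|u_q-\bar u\|\le\varepsilon^{\beta/4}$. Then there is a solution of (5.1) at level $q+1$ which satisfies (I1)–(I3) and*

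$$\|u_{q+1}-u_q\|\le\kappa\,\delta_{q+1}^{1/2}.$$

The proof has six steps. Step 1 mollifies the flow, and Step 2 splits the stress into pieces of rank one. Each piece will be cancelled by a plane wave which is switched on only when $\mu x_1$ lies in its own periodic family of intervals. Such waves do not interact, but they cancel the stress only on average. Step 3 removes the difference by a linear correction. Steps 4 and 5 add the waves and compute the new stress, and Step 6 closes the induction. The proof of the lemma used in Step 3 is postponed to Subsection 5.4.

### 5.2. Proof of Theorem B

We start from $u_0=\bar u$, $\Pi_0=0$ and $R_0=\chi_0\bar R$. Since $\|\nabla^nR_0\|\lesssim\varepsilon\rho_0^{-n}$, $\varepsilon\ll\delta_1$ and $\rho_0^{-1}\ll T_0$, the inductive assumptions hold for $q=0$. The increments given by Proposition 5.1 are at most $\lambda_q^{-\beta/2}$. Their sum is less than $\varepsilon^{\beta/4}$, so the proposition can be applied for every $q$.

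Interpolating with (I2), we get

$$\|u_{q+1}-u_q\|_{C^\alpha}\lesssim\kappa\,\lambda_{q+1}^{\alpha-\beta}\le\lambda_q^{-(\beta-\alpha)/2}.$$

Hence $u_q\to\bar u+d$ in $C^\alpha$. The field $d$ is divergence-free, vanishes outside $\omega$, and satisfies $\|d\|_{C^\alpha}\lesssim\varepsilon^{(\beta-\alpha)/2}$.

Since $\bar R$ vanishes on $\partial\omega$, the field $\mathbf 1_\omega\bar R$ is Lipschitz with norm $\lesssim\varepsilon$, and it is the uniform limit of $\chi_q\bar R$. Set

$$Y=(\bar u+d)\otimes(\bar u+d)-\bar u\otimes\bar u+\mathbf 1_\omega\bar R .$$

Passing to the limit in (5.1) gives $\mathbb P\operatorname{div}Y=0$. Thus $\operatorname{div}Y+\nabla\Pi=0$ for some $\Pi$. By the scale-invariant Schauder estimate,
$$[\Pi]_{C^\alpha}\lesssim[Y]_{C^\alpha}\lesssim\varepsilon^{(\beta-\alpha)/2}.$$
The complement of $\overline\omega$ is connected and $Y$ vanishes on it, so we may normalize $\Pi=0$ outside $\omega$. Every point of $\omega$ is at bounded distance from $\partial\omega$, hence $\|\Pi\|$ obeys the same bound.

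Finally, extend $d$ and $\Pi$ by zero from $\omega$ to $\Omega$. With the fields of Lemma 3.1, define $u=\bar u+d$ and $p=\bar p+\Pi$. Then

$$\operatorname{div}(u\otimes u)+\nabla p+ge_3=\operatorname{div}Y+\nabla\Pi=0\qquad\text{in }\Omega .$$

The boundary conditions hold because $d$ and $\Pi$ vanish on $\partial\Omega$. This proves Theorem B with any $c<(\beta-\alpha)/2$. ∎

### 5.3. Proof of Proposition 5.1

**Step 1: Mollification.** Let $\eta_\ell$ be a compactly supported mollifier at scale $\ell=(\kappa\lambda_q)^{-1}$ whose moments of orders $1,\dots,L$ vanish. Define

$$
\begin{gathered}
v=\bar u+(u_q-\bar u)*\eta_\ell,\qquad R=R_q*\eta_\ell+(\chi_{q+1}-\chi_q)\bar R,\\
R^{\rm mol}=v\otimes v-u_q\otimes u_q+R_q-R_q*\eta_\ell .
\end{gathered}
$$

The fields $v-\bar u$, $R$ and $R^{\rm mol}$ are supported in $\omega(10\rho)$, and

$$\operatorname{div}\big(v\otimes v-\bar u\otimes\bar u+\chi_{q+1}\bar R\big)+\nabla\Pi_q=\operatorname{div}(R+R^{\rm mol}).\tag{5.2}$$

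By (I2) and the vanishing moments, for $n\le L$ we have

$$\|\nabla^n(v-u_q)\|+\|\nabla^n(R_q*\eta_\ell-R_q)\|+\|\nabla^nR^{\rm mol}\|\lesssim\kappa^{-L}(\kappa\lambda_q)^n.\tag{5.3}$$

We claim that $v$ satisfies (4.1) and that $R\in\mathcal C^{K'}_{\rm s}(\delta_{q+1})$. Let $f$ be either $\nabla v/T_q$ or $(R_q*\eta_\ell)/\delta_{q+1}$.

For $k\le K$, expand $D^kf$ in space derivatives and compare it with the corresponding expression in (I3). By (5.3) and the choice of $L$, the difference is $\lesssim1$. Hence $\|D^kf\|\lesssim T_q^k$. We also have the crude bound $\|\nabla^nD^kf\|\lesssim(\kappa\lambda_q)^{n+k}$ for all $n$. Interpolating between the two, with $n\ge\max\{a,K/\sigma\}$, gives

$$\|\nabla^aD^kf\|\lesssim T_q^k(\kappa\lambda_q)^a\lambda_q^{ka/n}\le T_q^k\Lambda^a\qquad(a\ge0,\ k\le K).$$

For $K<k\le K'$ we estimate the last $k-K$ material derivatives as space derivatives. This gives

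$$\|\nabla^aD^kf\|\lesssim T_q^K\Lambda^{k-K+a}\le T_q^k\,\lambda_q^{2N+2}\Lambda^a\le T^k\Lambda^a,$$

because $\lambda_q^{2N+2}\le\kappa^K$. In particular (4.1) holds.

Finally, $|\bar R|\lesssim\rho_q=\delta_{q+1}$ on the support of $\chi_{q+1}-\chi_q$. So $(\chi_{q+1}-\chi_q)\bar R$ is regular of size $\delta_{q+1}$, and the claim follows from Lemma 4.1(3).

**Step 2: Decomposition of the stress.** Choose $\psi\in C_c^\infty(-1,1)$ with $\sum_{i\in\mathbb Z}\psi(\cdot-i)^2=1$, and put $\psi_i=\psi(Tx_1-i)$. Let $\iota=(i,j)$, where $1\le j\le6$ and the slab $\{|x_1-i/T|\le1/T\}$ meets $\omega$. On this slab we solve

$$v\cdot\nabla\phi_\iota=0,\qquad\phi_\iota=k_j\cdot x\quad\text{on }\{x_1=i/T\}.$$

The function $\phi_\iota-k_j\cdot x$ is periodic in $(x_2,x_3)$. The gradient $\xi_\iota=\nabla\phi_\iota$ satisfies

$$D\xi_\iota=-G^{\mathsf T}\xi_\iota,\qquad\xi_\iota=k_j-\frac{k_j\cdot v}{v_1}\,e_1\quad\text{on }\{x_1=i/T\}.$$

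Lemma 4.4 bounds its space derivatives. The equation and Lemma 4.1(2) then give $\xi_\iota\in\mathcal C_{\rm s}^{K'}(1)$. Since $\|G\|\lesssim T/\kappa$, we also have
$$|\xi_\iota-k_j|\lesssim\|v_2\|+\|v_3\|+\kappa^{-1},$$
which is small when $\varepsilon$ is small.

Let $\zeta$ be a regular cutoff, equal to $1$ on $\omega(10\rho)$ and supported in $\omega(9\rho)$. Since $|R|/A\lesssim\kappa^{-1}$, we may define

$$a_\iota=A^{1/2}\,\zeta\,\psi_i\,\Gamma_j\big(I-R/A,\ \xi_{(i,1)},\dots,\xi_{(i,6)}\big),\qquad V_\iota=\xi_\iota\times m_j,\qquad M_\iota=a_\iota^2\,V_\iota\otimes V_\iota .$$

Lemmas 4.1 and 4.5 give

$$a_\iota\in\mathcal C_{\rm s}^{K'}(A^{1/2}),\qquad M_\iota\in\mathcal C^{K'}_{\rm s}(A),\qquad\sum_\iota M_\iota=A\zeta^2I-R .\tag{5.4}$$

**Step 3: The linear correction.** Fix twelve smooth $2\pi$-periodic functions with pairwise disjoint supports, each having a square with mean $2$. Assign one of them, denoted by $\gamma_\iota$, to each value of $(i\bmod2,\,j)$. From now on $\gamma_\iota$ is evaluated at $\mu x_1$. The products $\gamma_\iota a_\iota$ have pairwise disjoint supports. Define

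$$M=\sum_\iota\big(1-\tfrac12\gamma_\iota^2\big)M_\iota .$$

**Lemma 5.2.** *There are a divergence-free field $z\in\mathcal C^{K+2}_{\rm m}(Z)$ and a smooth scalar $\pi$, both supported in $\omega(6\rho)$, such that*

$$r^{\rm lin}:=\operatorname{div}\big(v\otimes z+z\otimes v+\pi I-M\big)$$

*belongs to $\mathcal C^K_{\rm m}$ with negligible size.*

We put $\tilde v=v+z$. Note that $\nabla z\in\mathcal C_{\rm m}^{K+2}(\vartheta T)$, and that $\vartheta\le\kappa^{-1}$.

**Step 4: The waves.** Define $\tilde\phi_\iota$, $\tilde\xi_\iota$ and $\tilde V_\iota$ as in Step 2, with $\tilde v$ in place of $v$. The difference $y=\tilde\xi_\iota-\xi_\iota$ solves

$$\tilde v\cdot\nabla y+\tilde G^{\mathsf T}y=-(\tilde G-G)^{\mathsf T}\xi_\iota-z\cdot\nabla\xi_\iota,$$

where $\tilde G$ is the gradient matrix of $\tilde v$. The right-hand side belongs to $\mathcal C_{\rm m}^{K+2}(\vartheta T)$. The tangential derivatives of order $n$ of the initial value are $\lesssim Z\Lambda^n\le\vartheta\Lambda^n$. Lemma 4.4 bounds the space derivatives of $y$. Writing $D=\tilde v\cdot\nabla-z\cdot\nabla$ and using Lemma 4.1(2), we obtain

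$$\tilde\xi_\iota-\xi_\iota\in\mathcal C^{K+2}_{\rm m}(\vartheta).\tag{5.5}$$

In particular $|\tilde\xi_\iota|\ge1/2$. Since $\lambda$ is an integer, $e^{\mathrm i\lambda\tilde\phi_\iota}$ is well defined on the slab. We have $D\tilde\phi_\iota=-z\cdot\tilde\xi_\iota$, and $\lambda Z\le\hat T$ by (3.4). Hence

$$e^{\mathrm i\lambda\tilde\phi_\iota}\in\mathcal C^{K+1}_{\rm f}(1).\tag{5.6}$$

We now set $u_{q+1}=\tilde v+w$, where

$$w=\sum_\iota\operatorname{curl}\big(\lambda^{-1}\gamma_\iota a_\iota\sin(\lambda\tilde\phi_\iota)\,m_j\big)=w_o+w_c,$$

$$w_o=\sum_\iota\gamma_\iota a_\iota\cos(\lambda\tilde\phi_\iota)\,\tilde V_\iota,\qquad w_c=\lambda^{-1}\sum_\iota\sin(\lambda\tilde\phi_\iota)\,\nabla(\gamma_\iota a_\iota)\times m_j .$$

By (5.4)–(5.6),

$$w_o\in\mathcal C^K_{\rm f}(A^{1/2}),\qquad w_c\in\mathcal C^K_{\rm f}(A^{1/2}\Lambda/\lambda).\tag{5.7}$$

**Step 5: The new stress.** Because the supports are disjoint,

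$$w_o\otimes w_o=\sum_\iota\tfrac12\gamma_\iota^2a_\iota^2\,\big(1+\cos(2\lambda\tilde\phi_\iota)\big)\,\tilde V_\iota\otimes\tilde V_\iota .$$

By (5.4), we also have $R+M-A\zeta^2I=-\sum_\iota\frac12\gamma_\iota^2M_\iota$. Let $\Pi_{q+1}=\Pi_q+\pi-A\zeta^2$. Using (5.2), the left-hand side of (5.1) at level $q+1$ becomes

$$\operatorname{div}\big(R^{\rm mol}+R'\big)+\operatorname{div}M'+r^{\rm lin},$$

where

$$R'=z\otimes z+\sum_\iota\tfrac12\gamma_\iota^2a_\iota^2\big(\tilde V_\iota\otimes\tilde V_\iota-V_\iota\otimes V_\iota\big)+\big(w\otimes w-w_o\otimes w_o\big),$$

$$M'=\tilde v\otimes w+w\otimes\tilde v+\sum_\iota\tfrac12\gamma_\iota^2a_\iota^2\cos(2\lambda\tilde\phi_\iota)\,\tilde V_\iota\otimes\tilde V_\iota .$$

By (3.4), (5.5) and (5.7), we have $R'\in\mathcal C^K_{\rm f}(A\vartheta+A\Lambda/\lambda)$.

We turn to $M'$. Since $\tilde v\cdot\nabla\tilde\phi_\iota=0$ and $\tilde V_\iota\cdot\nabla\tilde\phi_\iota=0$, no derivative falls on a phase when we compute $\operatorname{div}M'$. Thus $\operatorname{div}M'$ is a sum, with boundedly many terms at each point, of expressions

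$$\operatorname{Re}\big(e^{\mathrm il\lambda\tilde\phi_\iota}c\big),\qquad l\in\{1,2\},\qquad c\in\mathcal C^{K+1}_{\rm m}\big(A^{1/2}\mu+A\Lambda\big),$$

with $c$ supported in $\operatorname{supp}a_\iota$. Here $A^{1/2}\mu$ accounts for $\tilde v\cdot\nabla w+w\cdot\nabla\tilde v$, and $A\Lambda$ for the quadratic term.

With $\xi=\tilde\xi_\iota$, the symmetric matrix

$$\Sigma(c)=\frac{c\otimes\xi+\xi\otimes c}{|\xi|^2}-\frac{(c\cdot\xi)\,\xi\otimes\xi}{|\xi|^4}$$

satisfies $\Sigma(c)\xi=c$. Consequently

$$e^{\mathrm il\lambda\tilde\phi_\iota}c=\operatorname{div}\Big(e^{\mathrm il\lambda\tilde\phi_\iota}\frac{\Sigma(c)}{\mathrm il\lambda}\Big)-e^{\mathrm il\lambda\tilde\phi_\iota}\frac{\operatorname{div}\Sigma(c)}{\mathrm il\lambda}.$$

The last term has the same form as the left-hand side, and its size is smaller by a factor $\Lambda/\lambda\le\kappa^{-1}$. Applying the identity $N$ times, we obtain

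$$\operatorname{div}M'=\operatorname{div}R''+r^{\rm osc},\qquad R''\in\mathcal C^K_{\rm f}\big((A^{1/2}\mu+A\Lambda)/\lambda\big).$$

Here $R''$ is symmetric and supported in $\omega(9\rho)$, and $r^{\rm osc}$ belongs to $\mathcal C^K_{\rm f}$ with negligible size.

The sum $r^{\rm lin}+r^{\rm osc}$ is the divergence of a smooth symmetric matrix supported in $\omega(6\rho)$. By Lemma 4.3(2), it equals $\operatorname{div}R'''$, where $R'''$ is symmetric, supported in $\omega(4\rho)$, and belongs to $\mathcal C^K_{\rm f}$ with negligible size. We define

$$R_{q+1}=R^{\rm mol}+R'+R''+R'''.$$

Then (5.1) and (I1) hold at level $q+1$, and (3.3) gives

$$R_{q+1}-R^{\rm mol}\in\mathcal C^K_{\rm f}(\delta_{q+2}/\kappa).\tag{5.8}$$

**Step 6: Conclusion of the induction.** By (3.4) and (5.7),
$$z+w\in\mathcal C^K_{\rm f}(A^{1/2}),\qquad\nabla u_{q+1}\in\mathcal C^K_{\rm f}(\hat T).$$
Since $A^{1/2}\lambda=\hat T$, the operator $D_{q+1}=D+(z+w)\cdot\nabla$ maps $\mathcal C^k_{\rm f}(B)$ to $\mathcal C^{k-1}_{\rm f}(B\hat T)$ for $1\le k\le K$. Moreover,
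$$\lambda\le\lambda_{q+1},\qquad\hat T\le\kappa^{-1/2}T_{q+1}.$$
The spare powers of $\kappa$ absorb the implicit constants. This gives (I2) and (I3) for $u_{q+1}$. By (5.8), it also gives them for $R_{q+1}-R^{\rm mol}$, with an additional factor $1/2$.

For $R^{\rm mol}$ we use (5.3) and $\|\nabla^nu_{q+1}\|\lesssim\lambda_{q+1}^n$. For $n\le L$ and $k\le K$ these yield

$$\|\nabla^nR^{\rm mol}\|\lesssim\kappa^{-L}\lambda_{q+1}^n,\qquad\|D_{q+1}^kR^{\rm mol}\|\lesssim\kappa^{-L}\lambda_{q+1}^K .$$

This suffices, since $\kappa^{-L}\lambda_{q+1}^K\le\lambda_q^{-2}\le\delta_{q+2}/\kappa$. Finally, $\|u_{q+1}-u_q\|\lesssim A^{1/2}=\kappa^{1/2}\delta_{q+1}^{1/2}$. The proposition is proved. ∎

### 5.4. Proof of Lemma 5.2

Let $f=\operatorname{div}M$. We group the terms of $M$ according to $(i\bmod2,\,j)$ and use $\mu\le\Lambda$. Then $f$ is a sum of at most $24$ terms $H(\mu x_1)\,a$, where $H$ is a fixed smooth periodic function with zero mean and $a\in\mathcal C_{\rm s}^{K'}(A\Lambda)$ is supported in $\omega(9\rho)$.

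**Step 1: The source is a derivative of high order along the flow.** Let $H_N$ be the periodic function with zero mean whose $N$-th derivative is $H$. Since $Dx_1=v_1$,

$$H(\mu x_1)=\mu^{-N}(v_1^{-1}D)^N\big[H_N(\mu x_1)\big].$$

Moving the derivatives to the left, we have the operator identity $a\,(v_1^{-1}D)^N=\sum_{k=0}^ND^k\circ a_k$, with coefficients $a_k\in\mathcal C^{K'-N}_{\rm s}(A\Lambda T^{N-k})$. Summing over the terms of $f$, we get

$$f=\sum_{k=0}^ND^kf_k,\qquad f_k\in\mathcal C^{K'-N}_{\rm m}\big(A\Lambda\,\mu^{-N}T^{N-k}\big),\qquad\operatorname{supp}f_k\subset\omega(9\rho).\tag{5.9}$$

**Step 2: Division by the linearized operator.** Let $\mathcal L=\mathbb P(D+G)$. Since $\mathbb PD\mathbb Q=-\mathbb PG^{\mathsf T}\mathbb Q$, we have

$$\mathbb PD=\mathcal L\,\mathbb P+\mathbb P\mathcal B,\qquad\mathcal B=-G\mathbb P-G^{\mathsf T}\mathbb Q,$$

and $\mathcal B$ has weight $1$. We claim that, for every $k\ge0$,

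$$\mathbb PD^k=\mathcal L\,\mathbb P\sum_{i<k}D^i\mathcal A_{k,i}+\mathbb P\mathcal A_k,\tag{5.10}$$

where $\mathcal A_{k,i}$ has weight $k-1-i$ and $\mathcal A_k$ has weight $k$.

The case $k=0$ is trivial. For $k\ge1$ write $\mathbb PD^k=\mathcal L\mathbb PD^{k-1}+\mathbb P\mathcal BD^{k-1}$. By Lemma 4.2(1), $\mathcal BD^{k-1}=\sum_{i<k}D^i\mathcal B_i$ with $\mathcal B_i$ of weight $k-i$. Applying the induction hypothesis to each $\mathbb PD^i$ proves the claim.

Define

$$z^0=\mathbb P\sum_{k\le N}\sum_{i<k}D^i\mathcal A_{k,i}f_k,\qquad r=\sum_{k\le N}\mathbb P\mathcal A_kf_k .$$

The field $z^0$ is divergence-free, and $\mathbb Pf=\mathcal Lz^0+r$ by (5.9) and (5.10). Hence there is a scalar $\pi^0$ such that

$$(D+G)z^0+\nabla\pi^0=f-r .\tag{5.11}$$

Commuting $\mathbb P$ with $D^i$, we can also write $z^0=\sum_k\sum_{i<k}D^i\mathcal A'_{k,i}f_k$, where $\mathcal A'_{k,i}$ has weight $k-1-i$. By Lemma 4.2(2), each term belongs to $\mathcal C^{K+2}_{\rm m}$ with size

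$$\kappa A\Lambda\,\mu^{i-N}T^{N-1-i}\le\kappa A\Lambda/\mu=Z .$$

In the same way, $r$ belongs to $\mathcal C^{K+2}_{\rm m}$ with size $\kappa A\Lambda(T/\mu)^N$. This is negligible, because $T/\mu\le\kappa^{-1}$.

**Step 3: Localization.** Outside $\omega(8\rho)$ we have $D=\bar u\cdot\nabla$. By Lemma 4.2(3), the field $\mathcal A'_{k,i}f_k$ is regular there, of size $\kappa A\Lambda\mu^{-N}T^{N-1-i}$. So in this region each of the $i$ derivatives $D$ costs only $T$, instead of $\mu$. It follows that $z^0$ is regular of negligible size outside $\omega(8\rho)$. The same holds for $r$, by Lemma 4.2(3), and then for $\nabla\pi^0$, by (5.11).

Any two points of $\mathbb T_\varepsilon\setminus\omega(8\rho)$ can be joined inside this set by a path of length $\lesssim\lambda_q$. After subtracting a constant, $\pi^0$ is therefore regular of negligible size there as well.

Let $\theta$ be a regular cutoff, equal to $1$ on $\omega(8\rho)$ and supported in $\omega(7\rho)$. The function $\operatorname{div}(\theta z^0)=\nabla\theta\cdot z^0$ has zero mean and is regular of negligible size. By Lemma 4.3(1) it equals $\operatorname{div}V$, where $V$ is supported in $\omega(6\rho)$ and belongs to $\mathcal C^{K'}_{\rm s}$ with negligible size. We set

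$$z=\theta z^0-V,\qquad\pi=\theta\pi^0 .$$

Then $\operatorname{div}z=0$ and $z\in\mathcal C^{K+2}_{\rm m}(Z)$, since negligible sizes are at most $\delta_{q+2}/\kappa\le Z$. Using $\theta f=f$ and (5.11), we find

$$r^{\rm lin}=-\theta r+(D\theta)\,z^0+\pi^0\nabla\theta-(D+G)V .$$

Each of these terms belongs to $\mathcal C^K_{\rm m}$ with negligible size. ∎

## 6. Proof of Theorem A

### 6.1. Strategy of the proof

At depths between $h_-$ and $h_+$, a uniform stream with discharge $Q$ has too small a flow force. We supply the missing part by making the velocity non-uniform in $x_3$. The profile we use is a smooth version of the classical picture of a roller, in which a layer of still water lies over a uniform current. Theorem B then gives part (1). Part (2) follows from the constancy of the energy flux.

### 6.2. The profile of the jump

Let $S=Q^2/h_\pm+gh_\pm^2/2$, which by (1.1) is the same for both signs. Define

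$$F(h)=\frac{Sh-gh^3/2-Q^2}{Q^2}=\frac g{2Q^2}(h-h_-)(h_+-h)(h+h_-+h_+),$$

$$e(h)=\frac{(S-gh^2/2)^2}{2Q}+gQh .$$

On $[h_-,h_+]$ we have $F\ge0$ and $e'=-gQF\le0$.

**Lemma 6.1.** *For every $\eta>0$ there is a profile $(h,U)$, with constants $Q$ and $S$, such that $h$ is non-decreasing, $(h,U)=(h_\pm,Q/h_\pm)$ for $\pm X\ge1$, and*

$$\Big|\int_0^h\Big(\frac{U^2}2+gh\Big)U\,dx_3-e(h)\Big|\le\frac\eta2\qquad\text{for all }X .$$

*Proof.* Let $h=h_-\cos^2\tau(X)+h_+\sin^2\tau(X)$, where $\tau$ is smooth and non-decreasing, equal to $0$ for $X\le-1$ and to $\pi/2$ for $X\ge1$. Then $\sqrt{F(h(X))}$ is smooth in $X$, and it vanishes for $|X|\ge1$.

For $\nu>0$ put $F_\nu=F+\nu$. Let $f^0(X,s)$ be the $1$-periodic function of $s$ which equals $F_\nu^{1/2}$ on $[0,(1+F_\nu)^{-1})$ and $-F_\nu^{-1/2}$ on the rest of $[0,1)$. Its first three moments in $s$ are
$$0,\qquad1,\qquad F_\nu^{1/2}-F_\nu^{-1/2}.$$
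Mollify $f^0$ in $s$ with a non-negative kernel, and normalize the result so that its second moment is $1$. We obtain a smooth function $f(X,s)$ with zero mean. Set

$$\Phi=1+\sqrt F\,f,\qquad U(X,x_3)=\frac Qh\,\Phi\Big(X,\frac{x_3}h\Big).$$

As the mollification scale tends to zero, $\Phi\ge1-(1+o(1))\sqrt{F/F_\nu}$ uniformly in $X$. Since $F$ is bounded, $\Phi>0$ when this scale is small. We have $\int_0^1\Phi=1$ and $\int_0^1\Phi^2=1+F$, which is exactly (1.3).

Finally, $\int_0^1\Phi^3=1+3F+F^{3/2}\int_0^1f^3$. If first the mollification scale and then $\nu$ tend to zero, this converges to $(1+F)^2$ uniformly in $X$. The conclusion follows from the identity $Q^3(1+F)^2/(2h^2)+gQh=e(h)$. ∎

### 6.3. Conservation of fluxes

The boundary argument in the next lemma is standard; compare [BTW19].

**Lemma 6.2.** *For every steady flow, $\mathcal S$ is constant. If $u\in C^\alpha_{\rm loc}(\Omega)$ for some $\alpha>1/3$, then $\mathcal E$ is constant.*

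*Proof.* Let $J$ be continuous on $\overline\Omega$, with $\operatorname{div}J=0$ in $\Omega$ and $J\cdot n=0$ on $\partial\Omega$. Test the equation with
$$\phi(x_1)\,\chi(x_3/r)\,\chi\big((h-x_3)/r\big),$$
where $\phi\in C_c^\infty(\mathbb R)$ and $\chi$ is smooth, with $\chi=0$ on $(-\infty,1/2]$ and $\chi=1$ on $[1,\infty)$. The terms containing $\chi'$ tend to zero as $r\to0$, because $J_3$ and $J\cdot\nabla(h-x_3)$ are continuous and vanish on the bed and on the surface respectively. Hence the flux of $J$ through $\{x_1=\text{const}\}$ is constant.

The choice $J=u_1u+pe_1$ gives the first claim. For the second one it suffices to show that $J=(|u|^2/2+p+gx_3)u$ is divergence-free, and we argue as in [CET94].

Denote mollification at scale $r$ by a subscript, and let $Y_r=u_r\otimes u_r-(u\otimes u)_r$. On compact subsets of $\Omega$,

$$\operatorname{div}\Big(\Big(\frac{|u_r|^2}2+p_r+gx_3\Big)u_r\Big)=\operatorname{div}(Y_ru_r)-Y_r:\nabla u_r .$$

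There we have $|Y_r|=O(r^{2\alpha})$ and $|\nabla u_r|=O(r^{\alpha-1})$. Since $3\alpha>1$, the right-hand side tends to zero in the sense of distributions. ∎

### 6.4. Proof of Theorem A

For part (1), apply Theorem B to the profile of Lemma 6.1. The resulting flow has the surface $h(\varepsilon x_1)$ and equals the two uniform streams for $|x_1|\ge2/\varepsilon$. In particular it is a jump, and (1.2) holds. If $\varepsilon$ is small, then $\inf u_1>0$ and

$$|\mathcal E(x_1)-e(h(\varepsilon x_1))|\le\eta\qquad\text{for all }x_1 .$$

The function $e(h(\varepsilon x_1))$ is non-increasing, as required.

For part (2), suppose that $h_-\ne h_+$. Constancy of $\mathcal S$ gives (1.1), and hence (1.2). The right-hand side of (1.2) is not zero, while $\mathcal E$ is constant by Lemma 6.2. This is a contradiction. ∎
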